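\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\EL}{\mathcal{EL}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title[Relative biexactness in mapping class groups]{Relative biexactness and centralizers in mapping class groups}
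\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every subgroup $\Gamma$ of the mapping class group of an orientable surface of finite type is biexact relative to the centralizers of its nonabelian free subgroups. This family is optimal. In particular, mapping class groups are biexact relative to their curve stabilizers. As an application we obtain a complete classification: $\Gamma$ is biexact if and only if $L(\Gamma)$ is solid, if and only if $\Gamma$ does not contain $\Z\times\F_2$. The new examples include all extensions of closed surface groups by purely pseudo-Anosov groups. The proof carries the bidual upgrading technique of Kunnawalkam Elayavalli and Yang over to subgroups that are neither malnormal nor biexact.
\end{abstract}

\maketitle

\section{Introduction}

Ozawa's proof that hyperbolic groups have solid von Neumann algebras \cite{Oza04} isolated a dynamical condition, now called \emph{biexactness}. An exact group $\Gamma$ is biexact if the left-right action of $\Gamma\times\Gamma$ on the Stone--\v{C}ech remainder of $\Gamma$ is topologically amenable. The visible obstruction is an infinite subgroup with nonamenable centralizer, and in general there are others. By Sako's theorem \cite{Sak09}, no lattice in $\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb R)$ is biexact, although the torsion free irreducible ones have abelian centralizers. Even solidity of $L(\Gamma)$ does not force an exact group $\Gamma$ to be biexact \cite{Sol26}. One therefore asks for which geometric families centralizers tell the whole story. Results of this type are known for Coxeter groups \cite{BGO25} and for graph products of finite groups \cite{KEY26}.

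For groups that do have large centralizers, the useful notion is biexactness \emph{relative} to a family of subgroups \cite[Chapter 15]{BO08}, which locates commuting subalgebras of $L(\Gamma)$. It was established for graph products by Hoshino \cite{Hos26}. Building on \cite{Oya23,KEY26}, Chifan, Toyosawa and Yang \cite{CTY26} recently confirmed the conjecture of Ozawa and others that finitely generated exact relatively hyperbolic groups are biexact relative to their peripheral subgroups. Mapping class groups are a natural next case, but outside of low complexity they are not relatively hyperbolic in any proper way \cite{BDM09}. They are known to be exact \cite{Kid08,Ham09} and properly proximal \cite{HHL23}, and primeness is known for surface braid groups and related subgroups \cite{CKP16}. To our knowledge, two problems have remained open: whether they are biexact relative to their curve stabilizers, and which of their subgroups are biexact or have solid von Neumann algebras.

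In this paper we solve both problems. Throughout, $S$ is a connected orientable surface of finite type and $\Mod(S)$ is its mapping class group. Our main result is the following.

\begin{thm}\label{thm: main}
Every subgroup $\Gamma<\Mod(S)$ is biexact relative to the family
\[ \mathcal Z(\Gamma)=\{C_\Gamma(F): F<\Gamma \text{ is a free group of rank two}\}.\]
\end{thm}

We do not assume that $\Gamma$ is finitely generated or undistorted. The family $\mathcal Z(\Gamma)$ cannot be reduced: if $\Gamma$ is biexact relative to $\GG$, then every member of $\mathcal Z(\Gamma)$ is small relative to $\GG$ (Lemma \ref{lem: optimal}). A first consequence is the counterpart of the theorem of \cite{CTY26}.

\begin{corollary}\label{cor: curves}
If $S$ contains an essential curve, then $\Mod(S)$ is biexact relative to the stabilizers of curves. The same holds for each of its subgroups.
\end{corollary}

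The optimality of $\mathcal Z(\Gamma)$ is what yields a classification. Recall that $\Gamma$ has the Akemann--Ostrand property if the left and right regular representations induce a $*$-homomorphism from $C^*_\lambda(\Gamma)\otimes_{\min}C^*_\rho(\Gamma)$ to the Calkin algebra of $\ell^2(\Gamma)$.

\begin{corollary}\label{cor: classification}
For a subgroup $\Gamma<\Mod(S)$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is biexact.
\item $\Gamma$ has the Akemann--Ostrand property.
\item $L(\Gamma)$ is solid.
\item $\Gamma$ has no subgroup isomorphic to $\Z\times\F_2$.
\end{enumerate}
\end{corollary}

When $L(\Gamma)$ is not solid, we can say exactly which subalgebras are responsible. Below, $\prec$ denotes Popa's intertwining relation.

\begin{corollary}\label{cor: commutants}
Let $\Gamma<\Mod(S)$ and let $N\subset L(\Gamma)$ be a von Neumann subalgebra. Then $N'\cap L(\Gamma)$ is nonamenable if and only if $N\prec_{L(\Gamma)}L(C_\Gamma(F))$ for some free subgroup $F<\Gamma$ of rank two.
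\end{corollary}

Surface group extensions provide concrete examples. If $S$ is closed of genus at least two and $Q<\Mod(S)$, let $\Gamma_Q$ be the associated extension of $\pi_1(S)$ by $Q$. Hyperbolicity of $\Gamma_Q$ forces $Q$ to be convex cocompact, and Farb and Mosher \cite{FM02} asked whether every finitely generated purely pseudo-Anosov group is convex cocompact. The biexactness that hyperbolicity would provide holds regardless of the answer.

\begin{corollary}\label{cor: atoroidal}
If $Q<\Mod(S)$ is purely pseudo-Anosov, then $\Gamma_Q$ is biexact and $L(\Gamma_Q)$ is solid. This applies in particular to the fundamental groups of the atoroidal surface bundles of Kent and Leininger \cite{KL24}.
\end{corollary}

Theorem \ref{thm: extensions} determines all $Q$ for which $\Gamma_Q$ is biexact.

Let us describe the proof of Theorem \ref{thm: main}. The starting point is the upgrading technique of Kunnawalkam Elayavalli and Yang \cite{KEY26}, which goes back to \cite{DKE24}. One passes to the right invariant part of the bidual of $\ell^\infty(\Gamma)$, where there are enough projections to cut the boundary into pieces and treat each piece by its own argument. On the piece attached to an almost malnormal subgroup $H$, the translates indexed by the cosets of $H$ are orthogonal. That piece is therefore induced from $H$, and biexactness of $H$ makes it amenable.

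Both hypotheses on $H$ fail for curve stabilizers, and we make two changes. First, we let only the group acting on the \emph{left} shrink, while all constructions stay invariant under the entire group acting on the right. The inductive hypothesis then replaces biexactness of $H$. Second, we replace orthogonality by a finiteness statement, Proposition \ref{prop: trichotomy}. For a subsurface $Y$ and an ultrafilter $\omega$ on $\Mod(S)$, we look at the intersections $xd\cap Y$ as $x\to\omega$, for all curves $d$ at once. This makes right invariance automatic. Since $x$ preserves intersection numbers, whatever becomes infinitely long or infinitely repeated in $Y$ has almost no room to cross anything else that does. So either $\omega$ determines an ending lamination of $Y$, or it determines finitely many curves in $Y$, or $x^{-1}$ is constant along $\omega$ on each curve of $Y$. The last case is the source of the centralizers.

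The induction on complexity is modelled on Kida's proof of exactness \cite{Kid08}, and our main external input is his theorem that the action on ending laminations is amenable. Lemma \ref{lem: upgrade} is a bidual form of Ozawa's principle of amenability in stages \cite{Oza06}.

\subsection*{AI statement} The results and the text of this article were produced by an AI system.

\section{Preliminaries}\label{sec: prelims}

All groups are countable and discrete. We refer to \cite{BO08} for exactness and amenable actions, and to \cite{FM12} for mapping class groups.

\subsection{Relatively biexact groups}
We identify $\ell^\infty(\Gamma)$ with $C(\beta\Gamma)$, where $\beta\Gamma$ is the space of ultrafilters on $\Gamma$. Left and right translations are denoted by $(s\cdot f)(x)=f(s^{-1}x)$ and $\rho_t(f)(x)=f(xt)$. A function on $\Gamma$ is \emph{$\omega$-constant} if it is constant on some member of $\omega\in\beta\Gamma$. This is the case as soon as it takes finitely many values on a member of $\omega$.

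Let $\GG$ be a family of subgroups of $\Gamma$. A subset of $\Gamma$ is \emph{small relative to $\GG$} if it is covered by finitely many sets $sHt$ with $s,t\in\Gamma$ and $H\in\GG$. The ultrafilters containing no small set form a closed subset $\partial_\GG\Gamma\subset\beta\Gamma$, which is invariant under translations and inversion. We take the characterization in \cite[Proposition 15.2.3]{BO08} as the definition.

\begin{defn}
An exact group $\Gamma$ is \textbf{biexact relative to $\GG$} if the left-right action of $\Gamma\times\Gamma$ on $\partial_\GG\Gamma$ is topologically amenable. It is \textbf{biexact} if this holds for $\GG=\{\{1\}\}$.
\end{defn}

If all members of $\GG$ are small relative to $\GG'$, then $\partial_{\GG'}\Gamma\subset\partial_\GG\Gamma$. So biexactness relative to $\GG$ implies biexactness relative to $\GG'$.

\begin{lemma}\label{lem: optimal}
If $\Gamma$ is biexact relative to $\GG$ and $F<\Gamma$ is nonamenable, then $C_\Gamma(F)$ is small relative to $\GG$.
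\end{lemma}
\begin{proof}
Otherwise some $\omega\in\partial_\GG\Gamma$ contains $C_\Gamma(F)$. Then $\omega$ is fixed by the diagonal copy of $F$ in $\Gamma\times\Gamma$, whereas an amenable action has amenable stabilizers.
\end{proof}

\subsection{Biexactness through the bidual}
For a compact space $X$, the normal states of $C(X)^{**}$ are the regular Borel probability measures on $X$. Bounded Borel functions on $X$ embed in $C(X)^{**}$, compatibly with homeomorphisms and with bounded pointwise limits of sequences. If $X_0\subset X$ is closed, then $C(X_0)^{**}=1_{X_0}C(X)^{**}$. A superscript $\Gamma_r$ denotes the fixed points of the right translations.

The next criterion is a form of the characterization in \cite[Section 5.2]{KEY26}, where it is attributed to Peterson. We include the proof.

\begin{lemma}\label{lem: criterion}
Let $\Gamma$ be exact. If there is a u.c.p.\ map $\Phi:\ell^\infty(\Gamma)\to[C(\partial_\GG\Gamma)^{**}]^{\Gamma_r}$ that is equivariant for the left action of $\Gamma$, then $\Gamma$ is biexact relative to $\GG$.
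\end{lemma}
\begin{proof}
Put $C=C(\partial_\GG\Gamma)$, and fix a finite symmetric set $E\subset\Gamma$ and $\varepsilon>0$. By exactness there is a partition of unity $(f_g)_{g\in\Gamma}$ in $\ell^\infty(\Gamma)$, vanishing for $g$ outside a finite set $D$, such that $\sum_g|s\cdot f_g-f_{sg}|\leq\varepsilon$ for $s\in E$. For a partition of unity $a=(a_g)$ in $C^{**}$ vanishing outside $D$, define
\[ e(a)=\sum_{s\in E}\Big[\Big(\sum_g|s\cdot a_g-a_{sg}|-\varepsilon\Big)_++\sum_g|\rho_s(a_g)-a_g|\Big]\in C^{**}_+.\]
The family $\alpha=(\Phi(f_g))_g$ satisfies $e(\alpha)=0$, because $\Phi$ is positive, equivariant and has right invariant values.

By Kaplansky's theorem, followed by a continuous retraction of $[0,1]^D$ onto the simplex, $\alpha$ is a strong limit of partitions of unity $a^i$ in $C$ vanishing outside $D$. Then $e(a^i)\to0$ weakly in $C$. The map $e$ is convex, so Mazur's theorem gives a convex combination $a$ of the $a^i$ with $\|e(a)\|<\varepsilon$. The continuous map $m:\partial_\GG\Gamma\to\Prob(\Gamma)$, $m(\omega)=(a_g(\omega))_g$, satisfies
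\[ \|m(s\omega t)-s\cdot m(\omega)\|_1\leq3\varepsilon,\qquad s,t\in E.\]
Hence $\omega\mapsto m(\omega)\otimes m(\omega^{-1})\in\Prob(\Gamma\times\Gamma)$ is equivariant under $E\times E$ up to $6\varepsilon$.
\end{proof}

\subsection{Mapping class groups}
From now on $S$ has genus $g$, has $p$ punctures and no boundary, and has complexity $\xi(S)=3g-3+p\geq1$. This loses no generality in Theorem \ref{thm: main}. The remaining surfaces without boundary have mapping class group finite or $\mathrm{SL}_2(\Z)$, and the latter is also the group of the punctured torus. The group of a surface with boundary embeds in that of a punctured surface, by gluing twice punctured discs to the boundary \cite[Theorem 3.18]{FM12}.

We write $G=\Mod(S)$. This group is exact \cite{Kid08,Ham09}, and so are its subgroups. It is virtually torsion free, and each of its subgroups is virtually abelian or contains $\F_2$ \cite{McC85,Iva92}.

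\subsubsection{Curves and domains}
A \emph{curve} is an isotopy class of essential nonperipheral simple closed curves. We realize curves as geodesics of a complete hyperbolic metric of finite area. The set of curves is $\CC(S)$, the Dehn twist about $c$ is $T_c$, and $i(\cdot,\cdot)$ is the intersection number, extended to finite sets of curves by summation. A \emph{multicurve} is a possibly empty set of pairwise disjoint curves.

A \emph{domain} of a multicurve $\sigma$ is the completion $Y$ of a component of $S\setminus\sigma$ that is not a pair of pants. The symbols $\xi(Y)$, $\CC(Y)$ and $\Mod(Y)$ refer to the interior of $Y$, viewed as a punctured surface, and $\PMod(Y)$ is the subgroup fixing all its punctures. We regard $\CC(Y)$ as a subset of $\CC(S)$, and $\partial Y$ as a subset of $\sigma$. A set $P\subset\CC(Y)$ \emph{fills} $Y$ if each curve of $Y$ crosses a member of $P$. We use two finiteness facts.
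\begin{enumerate}
\item[(F1)] If $P$ is finite and fills $Y$, then $\{c\in\CC(Y): i(c,P)\leq k\}$ is finite for every $k$.
\item[(F2)] A set of curves with pairwise intersection numbers at most $k$ has cardinality bounded in terms of $k$ and $S$ \cite{JMM96}.
\end{enumerate}

Let $G^0_\sigma$ be the group of mapping classes that fix each puncture, each curve of $\sigma$ and both sides of each such curve. Cutting along $\sigma$ gives a central extension
\[ 1\to\langle T_c:c\in\sigma\rangle\to G^0_\sigma\to\prod_Y\PMod(Y)\to1,\]
where $Y$ runs over the domains of $\sigma$. Each $\PMod(Y)$ is generated by Dehn twists \cite[Chapters 3 and 4]{FM12}. For a set $\YY$ of domains of $\sigma$, let $G(\sigma,\YY)$ be the preimage of $\prod_{Y\in\YY}\PMod(Y)$, and put $\xi(\YY)=\sum_{Y\in\YY}\xi(Y)$. Thus $G(\emptyset,\{S\})$ has finite index in $G$, and $G(\sigma,\emptyset)$ is abelian. For $Y\in\YY$ we record the following.
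\begin{enumerate}
\item[(G1)] The kernel of $G(\sigma,\YY)\to\PMod(Y)$ is $G(\sigma,\YY\setminus\{Y\})$.
\item[(G2)] Let $c\in\CC(Y)$, and obtain $\YY_c$ from $\YY$ by replacing $Y$ with the domains of $\sigma\cup\{c\}$ inside $Y$. Then $\xi(\YY_c)=\xi(\YY)-1$, and $G(\sigma\cup\{c\},\YY_c)$ has index at most two in the stabilizer of $c$ in $G(\sigma,\YY)$.
\item[(G3)] The commutator subgroup of $G(\sigma,\YY)$ lies in the group generated by the twists $T_c$ with $c\in\bigcup_{Y\in\YY}\CC(Y)$.
\end{enumerate}
For (G2), the subgroup in question consists of the elements preserving the sides of $c$. For (G3), the listed twists generate $G(\sigma,\YY)$ together with the twists about $\sigma$, which are central.

\subsubsection{Weighted subsurface projections}
We use the projections of Masur and Minsky \cite[Section 2]{MM00}, but keep track of multiplicities. Let $Y$ be a domain and $a\in\CC(S)$. The \emph{strands} of $a$ in $Y$ are the closures in $Y$ of the components of $a\cap\operatorname{int}(Y)$. If $a\in\CC(Y)$, there is a single strand $\alpha=a$, and we put $\pi_Y(\alpha)=\{a\}$. Otherwise each strand $\alpha$ is an essential arc. A regular neighborhood $N_\alpha$ of the union of $\alpha$ with the boundary circles it meets is a pair of pants, and $\pi_Y(\alpha)$ is the set of its boundary curves that belong to $\CC(Y)$. This set is nonempty because $Y$ is not a pair of pants. For $c\in\CC(Y)$ define
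\[ w_Y(c,a)=\#\{\text{strands $\alpha$ of $a$ in $Y$}: c\in\pi_Y(\alpha)\},\qquad \pi_Y(a)=\{c:w_Y(c,a)>0\}.\]
These do not depend on the metric, so $w_{sY}(sc,sa)=w_Y(c,a)$ for $s\in G$. For a set of curves $\mu$ we put $\pi_Y(\mu)=\bigcup_{a\in\mu}\pi_Y(a)$.

\begin{lemma}\label{lem: projections}
Let $a,a'\in\CC(S)$, $c\in\pi_Y(a)$ and $c'\in\pi_Y(a')$.
\begin{enumerate}
\item We have $i(c,c')\leq4i(a,a')+4$. In particular $|\pi_Y(a)|$ is bounded independently of $a$.
\item If $w_Y(c,a)\,w_Y(c',a')>i(a,a')$, then $i(c,c')\leq4$.
\item We have $i(a,\partial Y)\leq2\sum_{b\in\CC(Y)}w_Y(b,a)$.
\item If $\mu$ fills $S$, then $\pi_Y(\mu)$ fills $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $c\in\pi_Y(\alpha)$ and $c'\in\pi_Y(\alpha')$, where the strands $\alpha,\alpha'$ cross $j$ times in the interior of $Y$. The curve $c$ consists of at most two parallel copies of $\alpha$ joined by arcs running along the boundary, and likewise for $c'$. Draw the boundary arcs of $c$ closer to the boundary than those of $c'$. Then the copies of the strands cross at most $4j$ times, and the boundary arcs of $c'$ meet the copies of $\alpha$ at most four times. So $i(c,c')\leq4j+4$. This proves (1), the last assertion coming from (F2). At most $i(a,a')$ pairs of strands cross, so in (2) we may choose a pair with $j=0$.

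For (3), each intersection point of $a$ with $\partial Y$ is an endpoint of a strand, and every strand has nonempty projection.

For (4), a curve $b\in\CC(Y)$ crosses a strand $\alpha$ of some member of $\mu$. Since both are geodesic, $b$ cannot be isotoped off $\alpha$. If $\alpha$ is closed we are done. Otherwise, a curve crossing no member of $\pi_Y(\alpha)$ can be isotoped into the pair of pants $N_\alpha$ or into its complement, and in both cases off $\alpha$. So $b$ crosses a member of $\pi_Y(\alpha)$.
\end{proof}

\subsubsection{Laminations}
Let $\PML(Y)$ be the compact metrizable space of projective measured laminations with compact support in the interior of $Y$. It contains $\CC(Y)$, and the intersection number extends continuously and homogeneously to measured laminations. The support of $\nu\in\PML(Y)$ is a finite disjoint union of minimal laminations, each of which is a closed geodesic or fills a subsurface; see \cite{CB88,Kid08}. Let $\partial\nu\subset\CC(Y)$ consist of the closed leaves and of the nonperipheral boundary curves of these subsurfaces. Equivalently,
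\begin{equation}\label{eq: boundary}
\partial\nu=\{c\in\CC(Y): i(c,\nu)=0,\text{ and } i(c,c')=0\text{ for all $c'\in\CC(Y)$ with } i(c',\nu)=0\}.
\end{equation}
So the condition $c\in\partial\nu$ is Borel in $\nu$. We call $\nu$ \emph{arational} if it crosses every curve of $Y$, which happens exactly when $\partial\nu=\emptyset$.

If $i(\nu,\nu')=0$, then minimal components of $\nu$ and $\nu'$ are equal or disjoint, and disjoint components fill disjoint subsurfaces. This has two consequences for such a pair.
\begin{enumerate}
\item[(L1)] If $\nu$ is arational, then $\nu'$ is arational with the same support.
\item[(L2)] The set $\partial\nu\cup\partial\nu'$ is a multicurve.
\end{enumerate}

The space $\EL(Y)$ of \emph{ending laminations} is the quotient of the set of arational elements of $\PML(Y)$ obtained by forgetting the measure. By \cite{Kla22} it is the Gromov boundary of the curve graph of $Y$.

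\begin{thm}[{Kida \cite[Chapter 3]{Kid08}; see also \cite{Ham09}}]\label{thm: Kida}
The action of $\Mod(Y)$ on $\EL(Y)$ is amenable with respect to every quasi-invariant probability measure. Consequently, for every Borel probability measure $m$ on $\EL(Y)$ there are Borel maps $b_n:\EL(Y)\to\Prob(\Mod(Y))$ such that
\[ \lim_n\int\|b_n(s\lambda)-s\cdot b_n(\lambda)\|_1\,dm(\lambda)=0,\qquad s\in\Mod(Y).\]
\end{thm}

The second sentence is Reiter's condition \cite{ADR00} for a quasi-invariant measure with respect to which $m$ is absolutely continuous. When $\xi(Y)=1$, the theorem is the classical amenability of the action of $\mathrm{PSL}_2(\Z)$ on the projective line, restricted to the irrationals.

\section{Upgrading biexactness}

\subsection{Amenability over a piece of the boundary}
We work in the abelian von Neumann algebra
\[ \RR=[\ell^\infty(G)^{**}]^{G_r},\]
equipped with the left action of $G$. It contains all right invariant bounded Borel functions on $\beta G$. For a subgroup $K<G$, a \emph{$K$-piece} is a Borel subset of $\beta G$ invariant under left translation by $K$ and under right translation by all of $G$.

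\begin{defn}
We say that $K$ is \textbf{amenable over} a $K$-piece $X$ if there is a $K$-equivariant u.c.p.\ map $\ell^\infty(G)\to1_X\RR$.
\end{defn}

Cutting by projections shows that this property passes to smaller $K$-pieces and to finite unions of $K$-pieces. An amenable subgroup $K$ is amenable over every $K$-piece, since $\ell^\infty(G)$ has a $K$-invariant state.

The following lemma is our replacement for malnormality. When the map $a$ in it is equivariant and takes Dirac values, it cuts $1_X$ into orthogonal projections permuted by $K$, which is the situation of \cite[Section 5]{KEY26}.

\begin{lemma}\label{lem: upgrade}
Let $X$ be a $K$-piece and let $I$ be a countable $K$-set. Assume that:
\begin{enumerate}
\item every orbit in $I$ contains a point $y$ whose stabilizer $K_y$ is amenable over $X$;
\item for every finite $E\subset K$, every $\varepsilon>0$ and every regular Borel probability measure $m$ on $\beta G$ concentrated on $X$, there is a right invariant Borel map $a:X\to\Prob(I)$ with
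\[ \int\|a(s\omega)-s\cdot a(\omega)\|_1\,dm(\omega)<\varepsilon,\qquad s\in E.\]
\end{enumerate}
Then $K$ is amenable over $X$.
\end{lemma}
\begin{proof}
In each orbit choose $y$ as in (1) and a $K_y$-equivariant u.c.p.\ map $\Phi_y:\ell^\infty(G)\to1_X\RR$. The formula $\Phi_{sy}(f)=s\cdot\Phi_y(s^{-1}\cdot f)$ defines maps indexed by all of $I$, and it then holds for all $y\in I$ and $s\in K$.

Given $a$ as in (2), the functions $a_y(\omega)=a(\omega)(y)$ are positive elements of $1_X\RR$ with sum $1_X$. As $\RR$ is abelian,
\[ \Phi^a(f)=\sum_{y\in I}a_y\Phi_y(f)\]
is a u.c.p.\ map into $1_X\RR$. For $s\in K$ we have $s\cdot\Phi^a(f)=\sum_y(s\cdot a_y)\Phi_{sy}(s\cdot f)$, and therefore
\[ |s\cdot\Phi^a(f)-\Phi^a(s\cdot f)|\leq\|f\|\sum_{y\in I}|s\cdot a_y-a_{sy}|.\]
The last sum is the Borel function $\omega\mapsto\|a(s^{-1}\omega)-s^{-1}\cdot a(\omega)\|_1$ on $X$. Applying (2) to averages of finitely many measures, we obtain a net of maps $a$ along which this function tends to $0$ in the weak$^*$ topology, for every $s\in K$. Any point-weak$^*$ cluster point of the maps $\Phi^a$ is u.c.p., takes values in $1_X\RR$ and is $K$-equivariant.
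\end{proof}

\subsection{The boundary seen from a domain}
We now prove the key geometric statement.

\begin{prop}\label{prop: trichotomy}
Let $Y$ be a domain and let $G_Y$ be its stabilizer in $G$. There is a partition $\beta G=\Omega^1_Y\sqcup\Omega^2_Y\sqcup\Omega^3_Y$ into $G_Y$-pieces with the following properties.
\begin{enumerate}
\item There is a Borel map $\lambda:\Omega^1_Y\to\EL(Y)$ with $\lambda(s\omega t)=s\lambda(\omega)$ for all $s\in G_Y$ and $t\in G$.
\item There is a Borel map $\Sigma$ from $\Omega^2_Y$ to the nonempty finite subsets of $\CC(Y)$ with $\Sigma(s\omega t)=s\Sigma(\omega)$ for all $s\in G_Y$ and $t\in G$.
\item If $\omega\in\Omega^3_Y$ and $c\in\CC(Y)$, then $x\mapsto x^{-1}c$ is $\omega$-constant.
\end{enumerate}
\end{prop}
\begin{proof}
We attach to each $\omega\in\beta G$ a set of laminations and a set of curves.

\smallskip
\emph{Escaping curves.} Consider a curve $d\in\CC(S)$ and a choice $x\mapsto c_x\in\pi_Y(xd)$, defined on a member of $\omega$, which is not $\omega$-constant. Let $\Lambda(\omega)\subset\PML(Y)$ be the set of the limits $\lim_{x\to\omega}[c_x]$ of all such choices, for all $d$. For $s\in G_Y$ and $t\in G$ we have $\pi_Y(sxtd)=s\pi_Y(x(td))$. Since $d\mapsto td$ permutes $\CC(S)$, it follows that $\Lambda(s\omega t)=s\Lambda(\omega)$.

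We claim that
\begin{equation}\label{eq: no crossing}
i(\nu,\nu')=0,\qquad \nu,\nu'\in\Lambda(\omega).
\end{equation}
Indeed, let $\nu,\nu'$ come from $c_x\in\pi_Y(xd)$ and $c'_x\in\pi_Y(xd')$. Only finitely many curves have length below a given bound, so the lengths $\ell(c_x)$ and $\ell(c'_x)$ tend to infinity along $\omega$. On the other hand, Lemma \ref{lem: projections}(1) gives $i(c_x,c'_x)\leq4i(xd,xd')+4=4i(d,d')+4$. Thus $i(c_x/\ell(c_x),c'_x/\ell(c'_x))\to0$, and \eqref{eq: no crossing} follows by continuity.

To check measurability, let $n$ bound the cardinalities $|\pi_Y(a)|$. List each $\pi_Y(a)$ as $p_1(a),\dots,p_n(a)$, padding with a symbol $*$. The set $\Omega_{d,j}$ of those $\omega$ for which $x\mapsto p_j(xd)$ is not $\omega$-constant is closed, and $\nu_{d,j}(\omega)=\lim_{x\to\omega}[p_j(xd)]$ is continuous on it. Any choice $c_x$ as above agrees with some $p_j(xd)$ on a member of $\omega$. Hence
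\[ \Lambda(\omega)=\{\nu_{d,j}(\omega): \omega\in\Omega_{d,j}\},\]
where $(d,j)$ runs over a countable set.

\smallskip
\emph{Heavy curves.} Put
\[ H(\omega)=\{c\in\CC(Y): \lim_{x\to\omega}w_Y(c,xd)=\infty\text{ for some }d\in\CC(S)\}.\]
As before $H(s\omega t)=sH(\omega)$, and the condition $c\in H(\omega)$ is Borel in $\omega$. Let $c,c'\in H(\omega)$ be witnessed by $d,d'$. There is $x\in G$ with
\[ w_Y(c,xd)\,w_Y(c',xd')>i(d,d')=i(xd,xd'),\]
so $i(c,c')\leq4$ by Lemma \ref{lem: projections}(2). By (F2), the set $H(\omega)$ is finite.

\smallskip
\emph{The partition.} Let $\Omega^1_Y$ be the set of $\omega$ such that $\Lambda(\omega)$ contains an arational lamination. Let $\Omega^3_Y$ be the set of $\omega$ such that $\Lambda(\omega)$ and $H(\omega)$ are both empty, and let $\Omega^2_Y$ be the rest. These are $G_Y$-pieces by the above.

If $\omega\in\Omega^1_Y$, then all elements of $\Lambda(\omega)$ have the same support $\lambda(\omega)\in\EL(Y)$, by \eqref{eq: no crossing} and (L1). It can be computed from the first pair $(d,j)$, in a fixed enumeration, with $\omega\in\Omega_{d,j}$. So $\lambda$ is Borel, and (1) holds.

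If $\omega\in\Omega^2_Y$, put
\[ \Sigma(\omega)=H(\omega)\cup\bigcup_{\nu\in\Lambda(\omega)}\partial\nu.\]
This set is nonempty, since either $H(\omega)\neq\emptyset$ or $\Lambda(\omega)$ contains a lamination that is not arational. The union over $\nu$ is a multicurve by \eqref{eq: no crossing} and (L2), so $\Sigma(\omega)$ is finite. The map $\Sigma$ is Borel by \eqref{eq: boundary}, and (2) holds.

Finally let $\omega\in\Omega^3_Y$, and fix a finite set $\mu$ of curves filling $S$. As $\Lambda(\omega)=\emptyset$, every function $x\mapsto p_j(xd)$ is $\omega$-constant. So there is a finite set $P\subset\CC(Y)$ with $\pi_Y(x\mu)=P$ on a member of $\omega$. As $H(\omega)=\emptyset$, the finitely many functions $x\mapsto w_Y(c,xd)$, with $c\in P$ and $d\in\mu$, are bounded on a member of $\omega$. By Lemma \ref{lem: projections}(3), so is
\[ i(\mu,x^{-1}\partial Y)=i(x\mu,\partial Y).\]
By (F1) the multicurve $x^{-1}\partial Y$ is $\omega$-constant. It has finitely many domains, and $x^{-1}Y$ is one of them. Hence there are $A\in\omega$ and a domain $Y'$ such that $x^{-1}Y=Y'$ and $\pi_Y(x\mu)=P$ for all $x\in A$. For such $x$ we have $x^{-1}P=\pi_{Y'}(\mu)$, which fills $Y'$ by Lemma \ref{lem: projections}(4). If $c\in\CC(Y)$ and $x\in A$, then $x^{-1}c\in\CC(Y')$ and
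\[ i(x^{-1}c,\pi_{Y'}(\mu))=i(c,P).\]
By (F1), $x^{-1}c$ takes finitely many values on $A$. This proves (3).
\end{proof}

\subsection{Proof of the main theorem}
For a subgroup $K<G$, define
\[ X_K=\{\omega\in\beta G: C_G(F)x\notin\omega\text{ for all $x\in G$ and all free $F<K$ of rank two}\}.\]
This is a closed $K$-piece, since $sC_G(F)xt=C_G(sFs^{-1})sxt$. If $K_0<K$, then $X_K\subset X_{K_0}$. In particular, if $K_0$ is amenable over $X_{K_0}$, then it is amenable over every $K$-piece contained in $X_K$.

\begin{thm}\label{thm: amenable over}
Every subgroup $K<G$ is amenable over $X_K$.
\end{thm}
\begin{proof}
If the conclusion holds for a subgroup $K_0<K$ of finite index, then it holds for $K$. Indeed, apply Lemma \ref{lem: upgrade} with $I=K/K_0$ and with $a$ constantly equal to the uniform measure. As $G(\emptyset,\{S\})$ has finite index in $G$, it therefore suffices to treat the subgroups $K<G(\sigma,\YY)$ for all $\sigma$ and $\YY$. We do so by induction on $\xi(\YY)$.

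If $K$ is amenable there is nothing to prove, and this covers the case $\YY=\emptyset$. So assume $K$ is nonamenable. Then $[K,K]$ is nonamenable, and it contains a free group $F$ of rank two. We claim that
\begin{equation}\label{eq: excluded}
X_K\cap\bigcap_{Y\in\YY}\Omega^3_Y=\emptyset.
\end{equation}
By (G3), there are curves $c_1,\dots,c_r\in\bigcup_{Y\in\YY}\CC(Y)$ with $F<\langle T_{c_1},\dots,T_{c_r}\rangle$. If $\omega\in\Omega^3_Y$ for all $Y\in\YY$, then there is $A\in\omega$ on which all the functions $x\mapsto x^{-1}c_k$ are constant. Fix $x_0\in A$. For $x\in A$, the element $xx_0^{-1}$ fixes every $c_k$, so it commutes with every $T_{c_k}$ and hence with $F$. Thus $A\subset C_G(F)x_0$ and $\omega\notin X_K$, proving the claim.

The group $K$ preserves each $Y\in\YY$. By \eqref{eq: excluded}, $X_K$ is the union of the finitely many $K$-pieces $X_K\cap\Omega^1_Y$ and $X_K\cap\Omega^2_Y$, with $Y\in\YY$. We show that $K$ is amenable over each of them.

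Let $X=X_K\cap\Omega^1_Y$. Take $I=\Mod(Y)$, on which $K$ acts by left multiplication through $K\to\PMod(Y)$. By (G1) every stabilizer is contained in $G(\sigma,\YY\setminus\{Y\})$, so it is amenable over $X$ by the inductive hypothesis. Given a measure $m$ concentrated on $X$, apply Theorem \ref{thm: Kida} to $\lambda_*m$. The maps $a=b_n\circ\lambda$ are Borel and right invariant, and for $s\in K$,
\[ \int\|a(s\omega)-s\cdot a(\omega)\|_1\,dm(\omega)=\int\|b_n(s\eta)-s\cdot b_n(\eta)\|_1\,d\lambda_*m(\eta)\longrightarrow0.\]
So Lemma \ref{lem: upgrade} applies.

Let $X=X_K\cap\Omega^2_Y$. Take $I=\CC(Y)$, and let $a(\omega)$ be the uniform measure on $\Sigma(\omega)$. This map is Borel, right invariant and $K$-equivariant. By (G2), each stabilizer $K_c$ has a subgroup of index at most two in $G(\sigma\cup\{c\},\YY_c)$. By the inductive hypothesis and the first paragraph, $K_c$ is amenable over $X$. Again Lemma \ref{lem: upgrade} applies, and the induction is complete.
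\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
View $\beta\Gamma$ as a clopen subset of $\beta G$. For $F<\Gamma$ and $x\in G$, the set $C_G(F)x\cap\Gamma$ is empty or a right coset of $C_\Gamma(F)$ in $\Gamma$. Since $\mathcal Z(\Gamma)$ is invariant under conjugation, we get
\[ X_\Gamma\cap\beta\Gamma=\partial_{\mathcal Z(\Gamma)}\Gamma.\]
Multiplication by $1_{\beta\Gamma}$ commutes with left and right translations by $\Gamma$. It therefore defines a $\Gamma$-equivariant unital $*$-homomorphism from $1_{X_\Gamma}\RR$ to $[C(\partial_{\mathcal Z(\Gamma)}\Gamma)^{**}]^{\Gamma_r}$. A choice of representatives for $\Gamma\backslash G$ gives a $\Gamma$-equivariant unital $*$-homomorphism $\ell^\infty(\Gamma)\to\ell^\infty(G)$. Together with Theorem \ref{thm: amenable over}, we obtain a $\Gamma$-equivariant u.c.p.\ map
\[ \ell^\infty(\Gamma)\to\ell^\infty(G)\to1_{X_\Gamma}\RR\to[C(\partial_{\mathcal Z(\Gamma)}\Gamma)^{**}]^{\Gamma_r}.\]
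As $\Gamma$ is exact, Lemma \ref{lem: criterion} finishes the proof.
\end{proof}

\section{Application to solidity and surface group extensions}

\subsection{Curve stabilizers and relative commutants}
We use the following facts from \cite{Iva92}. An infinite subgroup of $G$ either contains a pseudo-Anosov element or has a nonempty canonical reduction system, which is a multicurve preserved by its normalizer. The centralizer of a pseudo-Anosov element is virtually cyclic.

\begin{proof}[Proof of Corollary \ref{cor: curves}]
Let $F<\Gamma$ be free of rank two. Suppose first that $F$ contains a pseudo-Anosov element $f$. Then $C_\Gamma(F)$ is finite. Indeed, otherwise it would contain a nontrivial power of $f$, whose centralizer would contain $F$. If $F$ has no pseudo-Anosov element, then $C_\Gamma(F)$ preserves a nonempty multicurve, so a subgroup of finite index fixes a curve. In both cases $C_\Gamma(F)$ is small relative to the curve stabilizers of $\Gamma$, and Theorem \ref{thm: main} applies.
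\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: classification}]
The implication (1) $\implies$ (2) is \cite[Lemma 15.1.4]{BO08}. Since $\Gamma$ is exact, (2) $\implies$ (3) is Ozawa's theorem \cite{Oza04}. For (3) $\implies$ (4), a copy of $\Z\times\F_2$ gives a diffuse subalgebra $L(\Z)$ with nonamenable relative commutant.

(4) $\implies$ (1): Let $F<\Gamma$ be free of rank two. If $z\in C_\Gamma(F)$ had infinite order, then $\langle z,F\rangle\cong\Z\times\F_2$, because $F$ has trivial center. So $C_\Gamma(F)$ is a torsion group. It is finite since $G$ is virtually torsion free. Thus $\mathcal Z(\Gamma)$ consists of finite groups, and $\Gamma$ is biexact by Theorem \ref{thm: main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: commutants}]
Put $M=L(\Gamma)$. By \cite[Theorem 15.1.5]{BO08}, if $\Gamma$ is biexact relative to $\GG$ and $N'\cap M$ is nonamenable, then $N\prec_ML(H)$ for some $H\in\GG$. With Theorem \ref{thm: main}, this gives one implication.

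Conversely, suppose $N\prec_ML(C_\Gamma(F))$. Passing to relative commutants \cite[Lemma 3.5]{Vae08} gives $L(C_\Gamma(F))'\cap M\prec_MN'\cap M$, and hence $L(F)\prec_MN'\cap M$. As $L(F)$ is a nonamenable factor, $N'\cap M$ is nonamenable.
\end{proof}

\begin{remark}
Biexactness is invariant under measure equivalence \cite{Sak09} and under isomorphism of group von Neumann algebras \cite{DP23}. By Corollary \ref{cor: classification}, among subgroups of mapping class groups, the property of containing $\Z\times\F_2$ is invariant under both relations.
\end{remark}

\subsection{Surface group extensions}
Let $S$ be closed of genus at least two, and put $\pi=\pi_1(S)$. For $Q<\Mod(S)<\Out(\pi)$, let $\Gamma_Q$ be the preimage of $Q$ in $\Aut(\pi)$. Identifying $\pi$ with its inner automorphisms, we have an extension
\[ 1\to\pi\to\Gamma_Q\to Q\to1,\]
in which $\phi\gamma\phi^{-1}=\phi(\gamma)$ for $\phi\in\Gamma_Q$ and $\gamma\in\pi$. By the Birman exact sequence and the Dehn--Nielsen--Baer theorem \cite[Chapters 4 and 8]{FM12}, $\Gamma_Q$ is a subgroup of the mapping class group of $S$ with one puncture. The fundamental group of an oriented $S$-bundle over an aspherical base with injective monodromy is of this form.

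\begin{thm}\label{thm: extensions}
The following are equivalent:
\begin{enumerate}
\item $\Gamma_Q$ is biexact.
\item $L(\Gamma_Q)$ is solid.
\item Every nontrivial conjugacy class of $\pi$ has amenable stabilizer in $Q$, and every $\phi\in\Gamma_Q$ whose image in $Q$ has infinite order has abelian fixed subgroup in $\pi$.
\end{enumerate}
\end{thm}
\begin{proof}
By Corollary \ref{cor: classification}, we must show that (3) fails exactly when $\Gamma_Q$ contains $\Z\times\F_2$.

Suppose the class of $\gamma\neq1$ has nonamenable stabilizer in $Q$. This stabilizer contains a free group of rank two. Lift its two generators to automorphisms fixing $\gamma$. The lifts generate a free group commuting with $\gamma$, which gives a copy of $\Z\times\F_2$. Suppose instead that $\phi$ has image of infinite order and nonabelian fixed subgroup. That subgroup contains $\F_2$ and commutes with $\phi$, and again we get $\Z\times\F_2$.

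Conversely, let $\langle z\rangle\times F<\Gamma_Q$, with $z$ of infinite order and $F$ free of rank two. If $F\cap\pi\neq1$, then $F\cap\pi$ is a nontrivial normal subgroup of $F$, hence nonabelian, and it is fixed pointwise by $z$. Nontrivial elements of $\pi$ have cyclic centralizers in $\pi$, so no nontrivial power of $z$ lies in $\pi$. Thus the second condition in (3) fails.

Now assume $F\cap\pi=1$, so that the image $\bar F$ of $F$ in $Q$ is free of rank two. If a nontrivial power of $z$ lies in $\pi$, then $\bar F$ fixes its conjugacy class. Otherwise the image $\bar z\in Q$ has infinite order and commutes with $\bar F$, so it is not pseudo-Anosov. Then $\bar F$ preserves the canonical reduction system of $\langle\bar z\rangle$, and a subgroup of finite index in $\bar F$ fixes an oriented curve. In both cases the first condition in (3) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: atoroidal}]
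A pseudo-Anosov mapping class fixes no nontrivial conjugacy class of $\pi$. So all the stabilizers in Theorem \ref{thm: extensions}(3) are trivial, and so is the fixed subgroup of every $\phi\in\Gamma_Q\setminus\pi$.
\end{proof}

\begin{thebibliography}{JMM96}

\bibitem[ADR00]{ADR00} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem[BDM09]{BDM09} J. Behrstock, C. Dru\c{t}u and L. Mosher, \emph{Thick metric spaces, relative hyperbolicity, and quasi-isometric rigidity}, Math. Ann. 344 (2009), 543--595.

\bibitem[BGO25]{BGO25} M. Blufstein, K. Goldman and K. Oyakawa, \emph{Strong solidity classification of Coxeter groups}, preprint, 2025.

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CB88]{CB88} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge Univ. Press, 1988.

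\bibitem[CKP16]{CKP16} I. Chifan, Y. Kida and S. Pant, \emph{Primeness results for von Neumann algebras associated with surface braid groups}, Int. Math. Res. Not. (2016), 4807--4848.

\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa and Z. Yang, \emph{Relative biexactness for relative hyperbolic groups and some applications}, arXiv:2608.23991.

\bibitem[DKE24]{DKE24} C. Ding and S. Kunnawalkam Elayavalli, \emph{Structure of relatively biexact group von Neumann algebras}, Comm. Math. Phys. 405 (2024).

\bibitem[DP23]{DP23} C. Ding and J. Peterson, \emph{Biexact von Neumann algebras}, arXiv:2309.10161.

\bibitem[FM02]{FM02} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002), 91--152.

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[Ham09]{Ham09} U. Hamenst\"adt, \emph{Geometry of the mapping class groups I: boundary amenability}, Invent. Math. 175 (2009), 545--609.

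\bibitem[HHL23]{HHL23} C. Horbez, J. Huang and J. L\'ecureux, \emph{Proper proximality in non-positive curvature}, Amer. J. Math. 145 (2023), 1327--1364.

\bibitem[Hos26]{Hos26} T. Hoshino, \emph{Relative bi-exactness and structural results for graph-wreath product von Neumann algebras}, arXiv:2601.18185.

\bibitem[Iva92]{Iva92} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[JMM96]{JMM96} M. Juvan, A. Malni\v{c} and B. Mohar, \emph{Systems of curves on surfaces}, J. Combin. Theory Ser. B 68 (1996), 7--22.

\bibitem[KEY26]{KEY26} S. Kunnawalkam Elayavalli and Z. Yang, \emph{Relative biexactness and mixing in von Neumann algebras}, arXiv:2606.11571.

\bibitem[Kid08]{Kid08} Y. Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. 196 (2008), no. 916.

\bibitem[KL24]{KL24} A. Kent and C. Leininger, \emph{Atoroidal surface bundles}, arXiv:2405.12067.

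\bibitem[Kla22]{Kla22} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022), 705--723.

\bibitem[McC85]{McC85} J. McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. 291 (1985), 583--612.

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

\bibitem[Oya23]{Oya23} K. Oyakawa, \emph{Bi-exactness of relatively hyperbolic groups}, J. Funct. Anal. 284 (2023).

\bibitem[Oza04]{Oza04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem[Oza06]{Oza06} N. Ozawa, \emph{Boundary amenability of relatively hyperbolic groups}, Topology Appl. 153 (2006), 2624--2630.

\bibitem[Sak09]{Sak09} H. Sako, \emph{The class $\mathcal S$ as an ME invariant}, Int. Math. Res. Not. (2009), 2749--2759.

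\bibitem[Sol26]{Sol26} \emph{Solid group von Neumann algebras beyond biexactness}, arXiv:2612.15272.

\bibitem[Vae08]{Vae08} S. Vaes, \emph{Explicit computations of all finite index bimodules for a family of $\mathrm{II}_1$ factors}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 743--788.

\end{thebibliography}

\end{document}
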